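\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title[The $L^2$ restriction norm of a $GL_3$ Maass form]{The order of magnitude of the $L^2$ restriction norm of a $GL_3$ Maass form}
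\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

How large can a Laplace eigenfunction be along a submanifold? On a general compact manifold its restricted $L^2$ norm can grow like a power of the eigenvalue \cite{BGT}. Hecke--Maass forms should behave much better. Their restriction norms are often mean values of $L$-functions, and Reznikov \cite{Rez} and Sarnak \cite{Sar} proposed studying them from this point of view. For an even form on $SL_2(\mz)$ with eigenvalue $\lambda$, Ghosh, Reznikov and Sarnak \cite{GRS} placed the norm along the imaginary axis between a constant and $\lambda^\varepsilon$.

For a Hecke--Maass cusp form $F$ on $SL_3(\mz)$ with $L^2$ norm $1$ and Laplace eigenvalue $\lambda_F$, the corresponding quantity is
\[
N(F)=\int_0^\infty\int_{SL_2(\mz)\backslash\mathcal H^2}\Big|F\begin{pmatrix}z_2y_1&\\&1\end{pmatrix}\Big|^2\frac{dx_2\,dy_2}{y_2^2}\frac{dy_1}{y_1},
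\qquad z_2=y_2^{-1/2}\begin{pmatrix}y_2&x_2\\&1\end{pmatrix}.
\]
Li and Young \cite{LY} proved that $N(F)\ll\lambda_F^\varepsilon|A_F(1,1)|^2$ for tempered $F$, where $A_F(1,1)$ is the first Fourier coefficient. Li, Liu and Young \cite{LLY} proved $N(F)\gg\lambda_F^{-\varepsilon}|A_F(1,1)|^2$ for tempered $F$ whose Langlands parameters are at least $\lambda_F^\varepsilon$ apart, and obtained conditional analogues in higher rank. They also conjectured an asymptotic formula for $N(F)$ with a main term of size $\log\lambda_F$.

We determine the order of magnitude of $N(F)$ for every $F$.

\begin{mytheo}\label{thm:main}
Let $F$ be any Hecke--Maass cusp form for $SL_3(\mz)$ with $L^2$ norm $1$. Let $\rho_F$ be the largest zero of $L(s,F\times\overline F)$ in $[\frac12,1)$, and put $\rho_F=\frac12$ if there is none. Then, with absolute implied constants,
\[
N(F)\asymp\cL:=\log(2+\lambda_F)+\frac1{1-\rho_F}.
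\]
\end{mytheo}

Remarks. The theorem is unconditional. It assumes neither temperedness nor any spacing of the parameters.

Let $R$ be the residue of $L(s,F\times\overline F)$ at $s=1$. By Lemma \ref{lem:RS}, $R\cL$ is comparable to a value $L(1+\delta,F\times\overline F)$ with $\delta\asymp1/\log\lambda_F$, which is $O(\lambda_F^\varepsilon)$ by \cite{XLi}. For tempered $F$ one has $|A_F(1,1)|^2\asymp1/R$. So Theorem \ref{thm:main} contains the bound of \cite{LY}, and replaces its factor $\lambda_F^\varepsilon$ by the correct one.

It was observed in \cite{LLY} that upper bounds for $N(F)$ imply lower bounds for $R$. Theorem \ref{thm:main} makes this link exact: $N(F)\ll\log(2+\lambda_F)$ holds in a family of forms if and only if $L(s,F\times\overline F)$ has no Landau--Siegel zero in that family. Ramakrishnan and Wang \cite[Theorem B]{RW} showed that $1-\rho_F\gg1/\log(2+\lambda_F)$ for symmetric-square lifts from $SL_2(\mz)$, that is, for self-dual $F$. This gives the order of magnitude conjectured in \cite{LLY} for these forms.

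\begin{mycoro}
Every $F$ as above satisfies $N(F)\gg\log(2+\lambda_F)$. If $F$ is self-dual, then
\[
N(F)\asymp\log(2+\lambda_F).
\]
\end{mycoro}

We do not prove the conjectured asymptotic formula. Our estimate for the ranges in which the conductor drops is as large as the main term, and we evaluate the mean square over even forms only for short Dirichlet polynomials. Nor do we exclude a Landau--Siegel zero when $F$ is not self-dual.

The paper is arranged as follows. Sections \ref{sec:back} and \ref{sec:RS} collect background and estimates for $L(s,F\times\overline F)$. In Section \ref{sec:norm} we start from the spectral formula of \cite{LY} and pass to Dirichlet polynomials without losing a logarithm. Sections \ref{sec:tools} and \ref{sec:mean} bound their mean square by means of test vectors and the geometry of numbers. Section \ref{sec:upper} deduces the upper bound. The point there is that all $L$-functions with conductor of a given size can be covered by a \emph{bounded} number of families. Section \ref{sec:lower} proves the lower bound.

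Several ideas are borrowed. Bounding periods by averaging a positive Hermitian form over translates of a test vector is the method of Bernstein and Reznikov \cite{BR}, applied to $GL_3\times GL_2$ by Frahm and Su \cite{FS}. Our choice of vectors, and the use of the center of the enveloping algebra in the Kirillov model, are in the spirit of Nelson and Venkatesh \cite{NV} and Nelson \cite{Nel}. Blomer \cite{Blo} used Rankin--Selberg unfolding to bound second moments in higher rank. The test function in Lemma \ref{lem:RS} comes from the Odlyzko--Poitou discriminant bounds \cite{Poi}, and the Bessel transforms in Section \ref{sec:lower} are treated as in \cite{LY}.

\section{Background on automorphic forms}\label{sec:back}

A general reference is \cite{Gol}. Embed $H=GL_2(\mr)$ in the upper left corner of $GL_3(\mr)$, put $\Gamma_H=GL_2(\mz)$, and let $\cN=\{n(x)\}$ be the upper unipotent subgroup of $H$. We identify a column $u\in\mr^2$ with $(\begin{smallmatrix}I&u\\&1\end{smallmatrix})$ and a row $u'\in\mr^2$ with $(\begin{smallmatrix}I&\\u'&1\end{smallmatrix})$. On $\cN\backslash H$ we use the measure $dx_1dx_2\,dy/y^2$, where $(x_1,x_2)$ is the bottom row and $y$ is the determinant.

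The representation $\pi$ of $GL_3(\mr)$ generated by $F$ is induced from characters $|\cdot|^{\mu_i}$ with $\mu_1+\mu_2+\mu_3=0$. The gamma factor of $L(s,F)$ is $\prod_i\Gamma_\mr(s+\mu_i)$, where $\Gamma_\mr(s)=\pi^{-s/2}\Gamma(s/2)$. By \cite{LRS}, $|\re\mu_i|\le2/5$ and the Satake parameters at $p$ have modulus at most $p^{2/5}$. Put $\alpha_i=-\im\mu_i$, ordered so that $\alpha_1\ge\alpha_2\ge\alpha_3$, and set
\[
d_{ij}=1+|\alpha_i-\alpha_j|,\qquad d=d_{12},\qquad T=d_{13},\qquad V=d_{12}d_{13}d_{23}.
\]
Passing to the dual form $F({}^tg^{-1})$ changes neither $N(F)$ nor $\cL$, so we assume $d\le d_{23}$. Then $d_{23}\asymp T$ and $V\asymp dT^2$.

Only finitely many forms have $T$ below a given bound, and $0<N(F)<\infty$ for each of them by \eqref{eq:spectral} below. We therefore assume that $T$ is large, so that $T\asymp\lambda_F^{1/2}$. Unitarity gives $\{\mu_i\}=\{-\overline{\mu_i}\}$. Hence $\re\mu_3=0$ and $\re\mu_1=-\re\mu_2$, and the latter can be nonzero only if $\alpha_1=\alpha_2$.

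Let $\lambda_F(l,n)$ be the Hecke-normalized coefficients of $F$, and define
\[
A(l,n)=R^{-1/2}\lambda_F(l,n),\qquad a(m)=\sum_{l^2n=m}|A(l,n)|^2.
\]
We have $|A(l,n)|=|A(n,l)|$. A smooth vector $v\in\pi$ is a function on $GL_3(\mz)\mr^\times\backslash GL_3(\mr)=SL_3(\mz)\backslash SL_3(\mr)$. We normalize its Whittaker function $W_v$ by
\begin{equation}\label{eq:Fourier}
v(g)=\sum_{\gamma\in\cN(\mz)\backslash\Gamma_H}\sum_{l,n\ge1}\frac{A(l,n)}{ln}W_v(\diag(ln,l,1)\gamma g).
\end{equation}
We need two facts about the Kirillov model. First, every smooth function $W$ on $H$ that satisfies $W(n(x)h)=e(x)W(h)$ and has compact support modulo $\cN$ is the restriction of some $W_v$ \cite[Proposition 5]{Jac}. We call such a $W$ a \emph{test function}. Second, by the Rankin--Selberg formula for the norm \cite{JS} and by \cite{Bar}, $\|v\|^2$ is an absolute constant times
\[
\|W_v\|^2:=\int_{\cN\backslash H}|W_v(h)|^2dh.
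\]
Applying Parseval's formula to \eqref{eq:Fourier}, first in $u$ and then on $\cN(\mz)\backslash\cN$, gives for any $k\ge0$
\begin{equation}\label{eq:Parseval}
\int_{\Gamma_H\backslash H}k(|\det h|)\int_{\mr^2/\mz^2}|v(uh)|^2du\,dh=\sum_m\frac{a(m)}m\int_{\cN\backslash H}|W_v(h)|^2k\Big(\frac{|\det h|}m\Big)dh.
\end{equation}

Let $\phi$ denote either an $L^2$-normalized even Hecke--Maass cusp form for $SL_2(\mz)$ with spectral parameter $\tau$, or the Eisenstein series $E(\cdot,\frac12+i\tau)$. In both cases $\tau$ is real, and we take $\tau>0$. For $n\ne0$ the $n$-th Fourier coefficient of $\phi$ is $2\rho_\phi\lambda_\phi(|n|)\sqrt yK_{i\tau}(2\pi|n|y)$, with $\lambda_\phi(1)=1$. Let $d\phi$ be $|\rho_\phi|^2/\cosh(\pi\tau)$ times the counting measure on cusp forms, and the same weight times $d\tau/2\pi$ on Eisenstein series.

\begin{mytheo}[Kuznetsov formula for even forms, \cite{CI}]\label{thm:Kuz}
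Let $f$ be even, entire and rapidly decreasing in horizontal strips. There are absolute constants $c_0>0$ and $c_\pm$ such that
\[
\int\lambda_\phi(n)\lambda_\phi(n')f(\tau)d\phi=c_0\delta_{n,n'}f^\flat(0)+\sum_\pm c_\pm\sum_{c\ge1}\frac{S(n,\pm n';c)}cI_\pm\Big(\frac{4\pi\sqrt{nn'}}c\Big),
\]
where $f^\flat(v)=\int_0^\infty f(\tau)\tau\tanh(\pi\tau)\cos(2\tau v)d\tau$ and
\[
I_+(x)=\int_\mr\cos(x\cosh v)f^\flat(v)dv,\qquad I_-(x)=\int_\mr\cos(x\sinh v)f^\flat(v)dv.
\]
\end{mytheo}
Here $I_\pm$ are the usual $J$- and $K$-Bessel transforms, rewritten with the standard integral representations of the Bessel functions.

\begin{mytheo}[Voronoi formula, \cite{MS}]\label{thm:Vor}
Let $\psi\in C_c^\infty(0,\infty)$ have Mellin transform $\widetilde\psi$, and let $b\bar b\equiv1\pmod q$. Then
\[
\sum_nA(l,n)e\Big(\frac{\bar bn}q\Big)\psi(n)=q\sum_\pm\sum_{n_1|ql}\sum_{n_2\ge1}\frac{A(n_2,n_1)}{n_1n_2}S\Big(lb,\pm n_2;\frac{lq}{n_1}\Big)\Psi_\pm\Big(\frac{n_1^2n_2}{q^3l}\Big),
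\]
where $\Psi_\pm(x)$ are fixed linear combinations of the integrals
\[
\int_{(\varepsilon)}(\pi^3x)^{-s}\prod_{i=1}^3\frac{\Gamma(\frac{1+s-\mu_i+k}2)}{\Gamma(\frac{-s+\mu_i+k}2)}\widetilde\psi(-s)ds\qquad(k=0,1;\ \varepsilon>0).
\]
\end{mytheo}

\section{The Rankin--Selberg $L$-function of $F\times\overline F$}\label{sec:RS}

Write $L(s)=L(s,F\times\overline F)$ and $Z(s)=\sum_ma(m)m^{-s}=L(s)/(R\zeta(3s))$. Put
\[
\gamma_F(s)=\prod_{i,j}\Gamma_\mr(s+\mu_i+\overline{\mu_j}),\qquad\xi(s)=s(s-1)\gamma_F(s)L(s).
\]
The function $\xi$ is entire of order one, is real on the real axis, satisfies $\xi(s)=\xi(1-s)$, and has its zeros $\rho$ in $0\le\re s\le1$; see \cite[Chapter 5]{IK}. Moreover $-L'/L(s)=\sum\Lambda_F(n)n^{-s}$ with $0\le\Lambda_F(n)\ll n^{4/5}\log n$. Stirling's formula gives
\begin{equation}\label{eq:gammaF}
\gamma_F'/\gamma_F(s)=\log V+O(\log(2+|s|))\qquad(\tfrac9{10}\le\re s\le3).
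\end{equation}

\begin{mylemma}\label{lem:RS}
We have
\begin{enumerate}
\item[(a)] $Z(1+1/\log T)\asymp\cL$;
\item[(b)] $\sum_{m\le X}a(m)\ll\cL X$ for all $X>0$;
\item[(c)] $\sum_{m\le V^{1/2}T^\eta}a(m)/m\gg_\eta\cL$ for fixed $0<\eta<1$ and large $T$.
\end{enumerate}
\end{mylemma}

\begin{proof}
(a) Let $\delta=1/\log T$. For $1<x\le2$, Hadamard's factorization gives
\begin{equation}\label{eq:Had}
\sum_\rho\re\frac1{x-\rho}=\frac{\xi'}\xi(x)\le\frac1{x-1}+3\log T+O(1).
\end{equation}
Taking $x=1+\delta/10$ shows that at most one zero, counted with multiplicity, lies within $\delta/100$ of $1$. Such a zero is real, hence equal to $\rho_F$. In the identity
\[
\log\frac{\xi(1+\delta)}{\xi(1)}=\sum_\rho\log\Big|\frac{1+\delta-\rho}{1-\rho}\Big|,
\]
every other zero contributes between $0$ and $O(\delta\re(1+\delta-\rho)^{-1})$. By \eqref{eq:Had} these contributions sum to $O(1)$. Using \eqref{eq:gammaF}, we obtain
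\[
Z(1+\delta)\asymp\frac{\xi(1+\delta)}{\delta\,\xi(1)}\asymp\frac1\delta\Big(1+\frac\delta{1-\rho_F}\Big)\asymp\cL.
\]

(b) If $X$ is at most a fixed power of $T$, this follows from (a). In general, smooth the sum of the coefficients of $L(s)$ by $e^{-m/X}$ and shift the contour to $\re s=\frac12$. The convexity bound gives $\sum_{m\le X}a(m)\ll X+R^{-1}T^{O(1)}X^{1/2}$. This covers the remaining $X$, since $R^{-1}=a(1)\ll\cL$.

(c) For $0<\varepsilon<1$ put
\[
\Phi(s)=\int_\mr\frac{e^{-\varepsilon|x|}}{2\cosh(x/2)}e^{(s-1/2)x}dx=\Phi(1-s).
\]
Since $\re\Phi(1+it)=\varepsilon/(\varepsilon^2+t^2)$, the maximum principle gives $\re\Phi\ge0$ throughout the critical strip. Thus
\[
0\le\sum_\rho\Phi(\rho)=\frac1{\pi i}\int_{(1+\varepsilon/2)}\Phi(s)\frac{\xi'}\xi(s)ds=\frac2\varepsilon+\log V-2\sum_n\frac{\Lambda_F(n)}{n^\varepsilon(n+1)}+O(1).
\]
For the gamma factor we moved to $\re s=9/10$, where $\Phi(s)\ll|s|^{-2}$ uniformly in $\varepsilon$, and used \eqref{eq:gammaF}. As $\sum\Lambda_F(n)n^{-2}\ll1$, it follows that
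\[
-\frac{Z'}Z(1+\varepsilon)\le-\frac{L'}L(1+\varepsilon)\le\frac1\varepsilon+\frac12\log V+O(1).
\]
The left side is the mean of $\log m$ for the probability measure $a(m)m^{-1-\varepsilon}/Z(1+\varepsilon)$. Take $\varepsilon=2/(\eta\log T)$. By Markov's inequality, the event $m\le V^{1/2}T^\eta$ has probability $\gg\eta$. Finally $Z(1+\varepsilon)\gg_\eta Z(1+\delta)$, because $\xi$ increases on $[1,\infty)$.
\end{proof}

The next lemma bounds the mass of any vector of $\pi$ on the lattices that meet a given box.

\begin{mylemma}\label{lem:box}
Let $B\subset\mr^3$ be a box centered at $0$, and let $v\in\pi$ be smooth. The integral of $|v|^2$ over those $g\in SL_3(\mz)\backslash SL_3(\mr)$ for which $\mz^3g$ has a nonzero point in $B$ is $O(\cL\vol(B)\|v\|^2)$. The same holds with the dual lattice $g^{-1}\mz^3$ in place of $\mz^3g$.
\end{mylemma}

\begin{proof}
Enlarge $B$ to an ellipsoid of comparable volume. After translating $v$ by an element of $SL_3(\mr)$, we may suppose that $B$ is a ball, of radius $r$ say. Majorize the condition on $g$ by the number of primitive vectors of $\mz^3g$ in $B$, and unfold. In the coordinates $g=(\det h)^{-1/3}uhk$ with $k\in SO(3)$, Haar measure is $|\det h|^{-1}du\,dh\,dk$ and the bottom row of $g$ has length $|\det h|^{-1/3}$. By \eqref{eq:Parseval} and Lemma \ref{lem:RS}(b), the integral is
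\[
\ll\int_{SO(3)}\int_{\cN\backslash H}\frac{|W_{\pi(k)v}(h)|^2}{|\det h|}\sum_{m\le r^3|\det h|}a(m)\,dh\,dk\ll\cL r^3\|v\|^2.
\]
For the last assertion, apply this to the dual form.
\end{proof}

\section{The restriction norm and Dirichlet polynomials}\label{sec:norm}

Write $\sigma=(\phi,t)$ with $t\in\mr$, and put $d\sigma=d\phi\,dt$, $\sigma_y=(\phi,t+y)$, $\beta_1=t+\tau$ and $\beta_2=t-\tau$. Define
\[
\lambda_\sigma(m)=m^{-it}\sum_{l^2n=m}A(l,n)\lambda_\phi(n),\qquad L(s,\sigma)=\sum_m\frac{\lambda_\sigma(m)}{m^s},
\]
and $\gamma(s,\sigma)=\prod_{k\le3,\,j\le2}\Gamma_\mr(s+\mu_k+i\beta_j)$. The product $\gamma(s,\sigma)L(s,\sigma)$ is entire, and the functional equation makes it real on $\re s=\frac12$. The spectral formula of Li and Young \cite[Sections 4 and 5]{LY} states that, for an absolute $c>0$,
\begin{equation}\label{eq:spectral}
N(F)=c\int|L(\tfrac12,\sigma)|^2\mathfrak h(\sigma)d\sigma,\qquad\mathfrak h(\sigma)=\frac{\cosh(\pi\tau)|\gamma(\frac12,\sigma)|^2}{\gamma_F(1)}.
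\end{equation}
It combines Parseval's formula with the archimedean integrals of Bump and Stade. In this form it needs no temperedness, since the normalization of the Whittaker function cancels between $N(F)$ and $\|F\|^2$.

Put
\[
q_i=(1+|\alpha_i-\beta_1|)(1+|\alpha_i-\beta_2|),\qquad Q=q_1q_2q_3,\qquad\cR=[\alpha_2,\alpha_1]\times[\alpha_3,\alpha_2],
\]
and let $\dist(\sigma)$ be the distance from $(\beta_1,\beta_2)$ to $\cR$. Stirling's formula gives
\[
\mathfrak h(\sigma)\asymp Q^{-1/2}\exp\Big(-\frac\pi2\Big[\sum_{i,j}|\alpha_i-\beta_j|-\sum_{i<k}|\alpha_i-\alpha_k|-|\beta_1-\beta_2|\Big]\Big).
\]
This also holds in the nontempered case, where the powers coming from $\re\mu_1$ and $\re\mu_2$ cancel because $\alpha_1=\alpha_2$. The piecewise linear function in brackets is tabulated in \cite[proof of Lemma 6.2]{LY}, and it is $\asymp\dist(\sigma)$. Hence, for absolute $c',c''>0$,
\begin{equation}\label{eq:weight}
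Q^{-1/2}e^{-c'\dist(\sigma)}\ll\mathfrak h(\sigma)\ll Q^{-1/2}e^{-c''\dist(\sigma)}.
\end{equation}

Fix a real $w\in C_c^\infty(1,2)$ with $\int w(x)^2dx/x=1$, and let
\begin{equation}\label{eq:DN}
D_N(\sigma)=\sum_m\frac{\lambda_\sigma(m)}{\sqrt m}w\Big(\frac mN\Big).
\end{equation}

\begin{mylemma}\label{lem:AFE}
For every fixed $K$,
\[
N(F)\ll_K\int\frac{Q^{-1/2}}{(1+\dist(\sigma))^K}\int_0^\infty|D_N(\sigma)|^2\Big(1+\frac N{\sqrt Q}\Big)^{-2}\frac{dN}Nd\sigma.
\]
\end{mylemma}

\begin{proof}
Fix $\sigma$, and set
\[
\Upsilon(x)=\frac1{2\pi i}\int_{(2)}\frac{\gamma(\frac12+s,\sigma)}{\gamma(\frac12,\sigma)}e^{s^2}x^{-s}ds,\qquad f(x)=\sum_m\frac{\lambda_\sigma(m)}{\sqrt m}\Upsilon(mx).
\]
The completed $L$-function is real on the critical line, so $|f(x)|=|f(1/x)|$. Plancherel's formula then gives
\[
\int_{-1}^1|L(\tfrac12,\sigma_y)|^2dy\ll\int_1^\infty|f(x)|^2\frac{dx}x.
\]
On the lines $\re s=2$ and $\re s=-1/20$ the ratio of gamma factors is $\ll Q^{\re s/2}e^{O(|s|)}$, and it has no poles between them. Thus $x^j\Upsilon^{(j)}(x)\ll_jk(x/\sqrt Q)$, where $k(x)=\min(x^{1/20},x^{-2})$.

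Write $\Upsilon(x)=\int\Upsilon(x)w(x/X)^2dX/X$, and apply Mellin inversion to $\Upsilon(x)w(x/X)$. We get
\[
f(x)=\int_0^\infty\int_\mr b(y,X)x^{-iy}D_{X/x}(\sigma_y)\,dy\frac{dX}X,\qquad b(y,X)\ll_{K'}\frac{k(X/\sqrt Q)}{(1+|y|)^{K'}},
\]
for any $K'$. Cauchy's inequality now yields
\[
\int_{-1}^1|L(\tfrac12,\sigma_y)|^2dy\ll\int_\mr(1+|y|)^{-K'}\int_0^\infty|D_N(\sigma_y)|^2\Big(1+\frac N{\sqrt Q}\Big)^{-2}\frac{dN}Ndy.
\]
Multiply by $Q^{-1/2}(1+\dist(\sigma))^{-K}$ and integrate over $\sigma$. Replacing $\sigma$ by $\sigma_y$ changes $Q$ and $1+\dist(\sigma)$ by factors $(2+|y|)^{O(1)}$. The lemma follows from \eqref{eq:spectral} and \eqref{eq:weight} on taking $K'$ large.
\end{proof}

\section{Some tools from the Kirillov model}\label{sec:tools}

Regard $\phi$ as a function on $\Gamma_H\backslash H$, and write $\sigma$ also for the unitary principal series generated by $\phi(h)|\det h|^{-it}$. Its parameters are $-i\beta_1,-i\beta_2$. Give its Whittaker model the invariant squared norm $\int_{\mr^\times}|W'(\diag(y,1))|^2dy/|y|$. For a test function $W$ put
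\[
J_\sigma(W)=\sum_{W'}\Big|\int_{\cN\backslash H}W(h)\overline{W'(h)}dh\Big|^2,
\]
where $W'$ runs over an orthonormal basis of smooth vectors. This is unchanged by right translation of $W$ under $H$. A column $u$ acts on test functions by $(uW)(h)=e(x_1u_1+x_2u_2)W(h)$, where $(x_1,x_2)$ is the bottom row of $h$.

\begin{mylemma}\label{lem:Bessel}
Let $W$ be a test function. For every $\sigma$,
\begin{equation}\label{eq:Uavg}
\int_{\mr^2}J_\sigma(uW)du=\int_{\cN\backslash H}|W(h)|^2\frac{dh}{|\det h|}.
\end{equation}
Moreover,
\begin{equation}\label{eq:Bessel}
\int|D_N(\sigma)|^2J_\sigma(W)d\sigma\ll\int_{\Gamma_H\backslash H}|\Phi_W(h)|^2dh,
\end{equation}
where
\[
\Phi_W(h)=\sum_{\gamma\in\cN(\mz)\backslash\Gamma_H}\sum_{l,n\ge1}\frac{A(l,n)}{ln}w\Big(\frac{l^2n}N\Big)W(\diag(ln,l)\gamma h).
\]
\end{mylemma}

\begin{proof}
For $x\in\mr^2\setminus\{0\}$ choose $h_x\in SL_2(\mr)$ with bottom row $x$. By Plancherel's formula on $\mr^2$, the left side of \eqref{eq:Uavg} is
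\[
\int_{\mr^2}\sum_{W'}\Big|\int_{\mr^\times}\frac{W(\diag(y,1)h_x)}{|y|}\overline{W'(\diag(y,1)h_x)}\frac{dy}{|y|}\Big|^2dx.
\]
For each $x$, the functions $W'(\diag(y,1)h_x)$ form an orthonormal basis of $L^2(\mr^\times,dy/|y|)$. This proves \eqref{eq:Uavg}.

Let $f$ be an automorphic form in $\sigma$, with first Fourier coefficient $W_f$. For $l,n\ge1$ its $n$-th coefficient equals $\lambda_\phi(n)n^{-1/2}(l^2n)^{it}W_f(\diag(ln,l)h)$. Unfolding therefore gives
\[
\langle\Phi_W,f\rangle=D_N(\sigma)\int_{\cN\backslash H}W\overline{W_f}.
\]
The squared norm of $W_f$ is an absolute constant times $\|f\|^2|\rho_\phi|^2/\cosh(\pi\tau)$, where for Eisenstein series $\|f\|$ is the norm in the induced representation. Indeed, by invariance it is enough to check this for the spherical vector, and there it is the formula $\int_0^\infty K_{i\tau}(y)^2dy=\pi^2/(4\cosh\pi\tau)$. Now \eqref{eq:Bessel} is Bessel's inequality in $L^2(\Gamma_H\backslash H)$.
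\end{proof}

We next describe the families over which we shall average. A \emph{datum} consists of indices $i,j$ and real numbers $s_\nu\ge1$ and $C_\nu\ge U_\nu\ge1$, for $\nu=1,2$. We require $s_1s_2=S:=d_{ij}$ and one of the following conditions:
\begin{enumerate}
\item[(I)] $\{i,j,k\}=\{1,2,3\}$, \ $C_1\ge d_{ik}+T/s_1$ and $C_2\ge d_{jk}+T/s_2$;
\item[(II)] $i=j=2$, so that $S=s_1=s_2=1$, and $C_1,C_2\ge dT$.
\end{enumerate}
Its \emph{family} $\cF$ is the set of $\sigma$ for which
\begin{equation}\label{eq:family}
\frac{q_i}S+\frac p{s_1}\le U_1,\qquad\frac{q_j}S+\frac p{s_2}\le U_2,\qquad\text{where }p=1+|\beta_1+\beta_2-\alpha_i-\alpha_j|.
\end{equation}
Let $E_{ab}$ be the standard basis of the Lie algebra of $GL_3(\mr)$, and put $b_\nu=E_{\nu3}$ and $c_\nu=E_{3\nu}$.

\begin{mylemma}\label{lem:vector}
There is an absolute constant $K_0$ with the following property. For every datum there is a test function $W$ with $\|W\|=1$, supported where $|\det h|\asymp S$, such that:
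\begin{enumerate}
\item[(a)] For $\sigma\in\cF$ and $\cB=\{u:|u_1|\le K_0U_1,\ |u_2|\le K_0U_2\}$, we have $\int_\cB J_\sigma(uW)du\gg1/S$.
\item[(b)] If $y\in\mr$ and $v_y\in\pi$ has Whittaker function $|\det|^{iy}W$ on $H$, then
\[
\|c_1^ac_2^bv_y\|\ll(1+|y|)^{O(1)}C_1^aC_2^b\qquad(a,b\in\{0,1\}).
\]
\end{enumerate}
\end{mylemma}

\begin{proof}
Right translation by $(\begin{smallmatrix}&1\\1&\end{smallmatrix})$ interchanges $u_1$ with $u_2$, and $c_1$ with $c_2$. So we may suppose $s_1\ge s_2$.

\emph{Construction.} Use the coordinates $h=n(x)(\begin{smallmatrix}rx_1&0\\x_1&x_2\end{smallmatrix})$, and let $\theta_1,\theta_2,\theta_r$ be the operators $x_1\partial_{x_1},x_2\partial_{x_2},r\partial_r$. On the restrictions of Whittaker functions to $H$ we have
\begin{gather*}
b_\nu=2\pi ix_\nu,\qquad E_{\nu\nu}=\theta_\nu,\qquad E_{33}=-\theta_1-\theta_2,\\
E_{21}=\frac{x_2}{x_1}(\theta_1-\theta_r),\qquad E_{12}=\frac{x_1}{x_2}(2\pi ir+\theta_2-\theta_r).
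\end{gather*}
In particular,
\[
\fD:=b_1b_2(E_{11}-E_{22})+b_2^2E_{12}-b_1^2E_{21}
\]
acts as multiplication by $(2\pi i)^3\det h$.

Let $\kappa_1=\mu_i-\re\mu_i$ and $\kappa_2=\mu_j-\re\mu_j$. Put $r_0=\pm(|\alpha_i-\alpha_j|/2\pi+2s_1)$, with the sign of $\alpha_j-\alpha_i$ (either sign if this is zero). Fix a nonzero smooth function $g$ supported in $[1,2]^2\times[-1,1]$. We take $W$ to be the multiple of
\[
e(x)\,x_1^{\kappa_1}x_2^{\kappa_2}|r|^{\kappa_1}g\Big(x_1,x_2,\frac{r-r_0}{s_1}\Big)
\]
with norm $1$. On its support, $|r|\asymp S$ and $2\pi ir+\kappa_2-\kappa_1\ll s_1$.

For an operator $X$, write $X=O(Y)$ if it acts on $g$ by a differential operator of bounded order whose coefficients, and each of their derivatives, are $\ll Y$ on $[1,2]^2\times[-1,1]$. Such estimates multiply under composition, and they imply $\|XW\|\ll Y$. The formulas above give
\begin{equation}\label{eq:sizes}
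b_\nu,\ E_{\nu\nu}-\kappa_\nu=O(1),\qquad E_{12}=O(s_1),\qquad E_{21}=O(s_2),\qquad\fD^{-1}=O(1/S).
\end{equation}

\emph{Identities.} Define
\begin{gather*}
P(z)=(E_{11}-z-1)(E_{22}-z)-E_{12}E_{21},\\
B_1(z)=b_1(E_{22}-z-1)-b_2E_{12},\qquad B_2(z)=b_2(E_{11}-z-1)-b_1E_{21}.
\end{gather*}
With primes denoting derivatives in $z$, we have $B_\nu'=-b_\nu$ and $P'=2z+1-E_{11}-E_{22}$. The commutation relations give
\begin{equation}\label{eq:comm}
[b_\nu,B_\nu]=0,\qquad b_1B_2-B_1b_2=B_2b_1-b_2B_1=\fD.
\end{equation}
By \eqref{eq:sizes}, $P(z)=O(S)$ and $B_2(z)=O(s_2)$ when $z=\kappa_1+O(1)$. Likewise $P(z)=O(S)$ and $B_1(z)=O(s_1)$ when $z=\kappa_2+O(1)$.

We use the Capelli elements (see \cite{HU}) in the following form. The determinant of the $n\times n$ matrix $(E_{ab}+(a-\frac{n+1}2-z)\delta_{ab})$, with the factors of each term ordered by rows, is central in the enveloping algebra. It acts on the principal series with parameters $\nu_1,\dots,\nu_n$ by $\prod_a(\nu_a-z)$. For $n=2$ this says that $P(z)$ acts on $\sigma$ by
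\[
\chi_\sigma(z)=(z+\tfrac12+i\beta_1)(z+\tfrac12+i\beta_2).
\]
For $n=3$, expansion along the last row shows that on $\pi$
\begin{equation}\label{eq:Capelli}
B_1(z)c_1+B_2(z)c_2=\mathfrak r(z):=P(z)(E_{33}-z+1)-\prod_{a=1}^3(\mu_a-z).
\end{equation}

\emph{Proof of} (a). Let $\ell$ be one of the functionals $\int(\cdot)\overline{W'}$ in the definition of $J_\sigma$. It annihilates the image of $P(z)-\chi_\sigma(z)$. For $a,b\le2$ we have $u^{-1}E_{ab}u=E_{ab}+u_bE_{a3}$, and so $u^{-1}Pu=P+u_1B_1+u_2B_2$. Therefore every test function $W_1$ satisfies
\[
\ell\big(u[P-\chi_\sigma+u_1B_1+u_2B_2]W_1\big)=0,\qquad\ell\big(u[P'-\chi_\sigma'-u_1b_1-u_2b_2]W_1\big)=0.
\]
Take $W_1=b_2\fD^{-1}W$ in the first relation and $W_1=B_2\fD^{-1}W$ in the second, and add. By \eqref{eq:comm},
\[
u_1\ell(uW)=\ell(uXW),\qquad X=\big((P-\chi_\sigma)b_2+(P'-\chi_\sigma')B_2\big)\fD^{-1}.
\]
Choose $z=\kappa_1$. Then $\chi_\sigma(z)\ll q_i$ and $P'-\chi_\sigma'=O(p)$, so $X=O((S+q_i+ps_2)/S)=O(U_1)$. Summing over $W'$ and applying \eqref{eq:Uavg}, we find
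\[
\int_{\mr^2}u_1^2J_\sigma(uW)du\ll U_1^2/S.
\]
The same argument with the subscripts interchanged and $z=\kappa_2$ gives the bound $U_2^2/S$ for the second moment of $u_2$. The total mass $\int J_\sigma(uW)du$ is $\asymp1/S$ by \eqref{eq:Uavg}. Chebyshev's inequality now proves (a).

\emph{Proof of} (b). Combining \eqref{eq:Capelli}, its derivative and \eqref{eq:comm}, we obtain
\[
\fD c_1=-B_2\mathfrak r'-b_2\mathfrak r,\qquad\fD c_2=B_1\mathfrak r'+b_1\mathfrak r.
\]
Thus $c_1$ and $c_2$ also act on $g$ by differential operators.

In case (I) take $z=\mu_i$. Then $E_{33}-z+1=\mu_k-\mu_i+O(1)$, whence $\mathfrak r(\mu_i)=O(Sd_{ik})$. In the derivative the leading terms cancel:
\[
\mathfrak r'(\mu_i)=(\mu_i-\mu_j+O(1))(\mu_k-\mu_i+O(1))-P(\mu_i)+(\mu_j-\mu_i)(\mu_k-\mu_i)=O(T).
\]
Hence $c_1=O(d_{ik}+T/s_1)$. Taking $z=\mu_j$ gives $c_2=O(d_{jk}+T/s_2)$ in the same way.

In case (II) take $z=\mu_2$. Then $P$ and $P'$ are $O(1)$, so $\mathfrak r=O(T)$ and $\mathfrak r'=O(dT)$.

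In both cases $c_\nu=O(C_\nu)$. Multiplying $W$ by $|\det|^{iy}$ replaces $g$ by $|x_1x_2r|^{iy}g$, whose derivatives grow polynomially in $y$, uniformly in the datum. This proves (b).
\end{proof}

\section{The mean-value result}\label{sec:mean}

Define the \emph{cost} of a datum to be $\mathcal C=S(C_1C_2)^{7/20}(U_1U_2)^{13/20}$.

\begin{mytheo}\label{thm:mean}
For every datum and every $1\le M\le V$,
\[
\int_\cF\int_0^\infty|D_N(\sigma)|^2\Big(1+\frac NM\Big)^{-2}\frac{dN}Nd\sigma\ll\sum_ma(m)\Big(1+\frac mM\Big)^{-2}+\cL\,\mathcal C,
\]
with an absolute implied constant.
\end{mytheo}

\begin{proof}
Fix $N$, and put
\[
Y=S/N,\qquad\zeta=(C_1C_2Y)^{-1},\qquad\vartheta=U_1U_2Y.
\]
We shall prove that
\begin{equation}\label{eq:fixedN}
\int_\cF|D_N(\sigma)|^2d\sigma\ll(N+SU_1U_2)\sum_{m\asymp N}\frac{a(m)}m+\cL\,\mathcal C\min(\vartheta^{1/20},\vartheta^{-7/20}).
\end{equation}
The theorem follows on integrating over $N$, since $SU_1U_2\le\mathcal C$ and since Lemma \ref{lem:RS}(a) gives $\sum_ma(m)m^{-1}(1+m/M)^{-2}\ll\cL$.

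Take $W$, $\cB$ and $v_y$ from Lemma \ref{lem:vector}, and write $w(x)=\int\widehat w(y)x^{iy}dy$. The function $\Phi_{uW}$ is supported where $|\det h|\asymp Y$, and \eqref{eq:Fourier} shows that
\[
\Phi_{uW}(h)=\int_\mr\widehat w(y)(N|\det h|)^{-iy}v_y(hu)dy.
\]
Apply \eqref{eq:Bessel} to $uW$ and integrate over $u\in\cB$. By Lemma \ref{lem:vector}(a) and Cauchy's inequality, the left side of \eqref{eq:fixedN} is $\ll S\int|\widehat w(y)|I(v_y)dy$, where
\[
I(v)=\int_{\substack{h\in\Gamma_H\backslash H\\|\det h|\asymp Y}}\int_\cB|v(hu)|^2du\,dh.
\]
Since $\widehat w$ decays rapidly, we write $v=v_y$ and suppress powers of $1+|y|$.

The function $u\mapsto v(hu)$ is periodic under the lattice $\Lambda_h=h^{-1}\mz^2$. Let $1/E(h)$ be the first minimum of $\Lambda_h$ with respect to $\cB$. Minkowski's second theorem gives, for any fixed $K$,
\begin{equation}\label{eq:count}
\#(\Lambda_h\cap K\cB)\ll_K1+\vartheta+E(h).
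\end{equation}
Let $K_1$ be a large absolute constant. If $E(h)\le2K_1(1+\vartheta)$, then
\[
\int_\cB|v(hu)|^2du\ll\frac{1+\vartheta}Y\int_{\mr^2/\mz^2}|v(uh)|^2du.
\]
We have $S(1+\vartheta)/Y=N+SU_1U_2$. So by \eqref{eq:Parseval} these $h$ give the first term of \eqref{eq:fixedN}.

It remains to bound the part $I_E$ of $I(v)$ with $E\le E(h)<2E$, where $E\ge K_1(1+\vartheta)$ is a power of $2$. We first convert it to an integral on $SL_3(\mz)\backslash SL_3(\mr)$. Let $\cB'=[0,1/C_1]\times[0,1/C_2]$. Sobolev's inequality in each variable gives
\[
|v(hu)|^2\ll C_1C_2\sum_{v'}\int_{\cB'}|v'(huu')|^2du',
\]
where $v'$ runs over the four vectors $(c_1/C_1)^a(c_2/C_2)^bv$ with $a,b\in\{0,1\}$. These have norm $O(1)$ by Lemma \ref{lem:vector}(b).

The measure $dh\,du\,du'$ is Haar measure on $SL_3(\mr)$ in the coordinates $(\det h)^{-1/3}huu'$. Let $\Omega$ be the set of such matrices with $|\det h|\asymp Y$, $E\le E(h)<2E$, $u\in\cB$ and $u'\in\cB'$. It is left invariant under $\Gamma_H$, embedded in $SL_3(\mz)$ by $\gamma\mapsto(\det\gamma)\diag(\gamma,1)$. Therefore
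\begin{equation}\label{eq:fold}
I_E\ll C_1C_2\sum_{v'}\int_{SL_3(\mz)\backslash SL_3(\mr)}|v'(g)|^2\mathfrak n(g)dg,
\end{equation}
where $\mathfrak n(g)$ is the number of cosets $\gamma\in\Gamma_H\backslash SL_3(\mz)$ with $\gamma g\in\Omega$.

To estimate $\mathfrak n(g)$, let $\Lambda=\mz^3g$ and $\Lambda^*=g^{-1}\mz^3$. Give rows and columns the norms
\[
|\ba|=Y^{1/3}\max(C_1|\ba_1|,C_2|\ba_2|,|\ba_3|),\qquad|\bb|^*=Y^{-1/3}\max\Big(\frac{|\bb_1|}{U_1},\frac{|\bb_2|}{U_2},|\bb_3|\Big).
\]
Their unit balls have volumes $8\zeta$ and $8\vartheta$. Also $|\ba\bb|\le3|\ba||\bb|^*$, because $U_\nu\le C_\nu$. A coset counted by $\mathfrak n(g)$ is determined by the bottom row $\ba\in\Lambda$ of $\gamma g$ together with the last column $\bb\in\Lambda^*$ of $(\gamma g)^{-1}$. Explicitly,
\[
\ba=(\det h)^{-1/3}(u_1',u_2',1),\qquad\bb=(\det h)^{1/3}\,{}^t(-u_1,-u_2,1+u'u).
\]
Thus $\ba\bb=1$ and $|\ba|,|\bb|^*\ll1$.

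The vectors of $\Lambda^*$ orthogonal to $\ba$ are $(\det h)^{1/3}\,{}^t(z_1,z_2,-u'z)$ with $z\in\Lambda_h$, and the norm of such a vector is comparable to the norm of $z$ defined by $\cB$. By \eqref{eq:count}, each $\ba$ is therefore paired with $O(E)$ vectors $\bb$. Moreover each $\ba$ is orthogonal to a nonzero $\bz\in\Lambda^*$ with $|\bz|^*\ll1/E$.

Suppose $\mathfrak n(g)>0$, and fix one pair $(\ba^0,\bb^0)$ and its vector $\bz$. For every $\ba$ that occurs, $\ba\bz$ is an integer of size $O(1/E)$. It vanishes if $K_1$ is large. So all these $\ba$ lie in the rank two lattice $\Lambda_0=\Lambda\cap\bz^\perp$. Let $\by$ be a shortest nonzero vector of $\Lambda_0$, and let $E'$ be the power of $2$ with $E'\le1+1/|\by|<2E'$. Then $|\by|\ll1/E'$.

The number of $\ba$ is $O(E')$. This is clear if $|\by|\gg1$. If $|\by|$ is small, then the integer $\by\bb^0$ vanishes. In that case the nonzero homomorphism $\ba\mapsto\ba\bb^0$ from $\Lambda_0$ to $\mz$ has kernel $\mz\by$, and it takes $O(1)$ values on the vectors in question. We conclude that
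\[
\mathfrak n(g)\ll EE'.
\]

We have found two short vectors: $\by\in\Lambda$ lies in a box of volume $O(\zeta/E'^3)$, and $\bz\in\Lambda^*$ lies in a box of volume $O(\vartheta/E^3)$. There is a third. The vectors $\bb^0$ and $\bz$ are linearly independent and $\det g=1$, so their cross product is a nonzero vector of $\Lambda$. Its coordinates are $\ll Y^{2/3}E^{-1}$ times $U_2$, $U_1$ and $U_1U_2$ respectively, so it lies in a box of volume $O(\vartheta^2/E^3)$.

For given $E$ and $E'$ the three boxes do not depend on $g$. Lemma \ref{lem:box} and \eqref{eq:fold} give
\begin{align*}
\sum_EI_E&\ll\cL C_1C_2\sum_{E,E'}EE'\min\Big(\frac\zeta{E'^3},\frac{\min(\vartheta,\vartheta^2)}{E^3}\Big)\\
&\le\cL C_1C_2\,\zeta^{13/20}\min(\vartheta,\vartheta^2)^{7/20}\sum_{E,E'}E^{-1/20}E'^{-19/20}\\
&\ll\cL C_1C_2(\zeta\vartheta)^{13/20}\min(\vartheta^{1/20},\vartheta^{-7/20}),
\end{align*}
where the last step uses $E\ge1+\vartheta$. Since $SC_1C_2(\zeta\vartheta)^{13/20}=\mathcal C$, this completes the proof of \eqref{eq:fixedN}.
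\end{proof}

\section{Covering the spectrum}\label{sec:upper}

Each use of Theorem \ref{thm:mean} produces one copy of its first term, so we can afford only boundedly many families for each size of the conductor. We say that a datum \emph{covers} a set of points $(\beta_1,\beta_2)$ if \eqref{eq:family} holds on that set. It is enough to verify the inequalities defining a datum and its family up to constant factors, since $U_\nu$ and $C_\nu$ may be multiplied by constants.

\begin{mylemma}\label{lem:cover}
On $\cR$ we have $1\le\sqrt Q\le V$. For $1\le M\le V$, the part of $\cR$ on which $M\le\sqrt Q<2M$ is covered by $O(1)$ data, each of cost
\[
\mathcal C\ll M\big((M/V)^{1/5}+T^{-1/65}\big).
\]
\end{mylemma}

\begin{proof}
For $\{i,j,k\}=\{1,2,3\}$ define
\[
\omega_i=\frac{q_i}{d_{ij}d_{ik}},\qquad\omega_i^*=\omega_i+\frac{\omega_j}{d_{ij}}+\frac{\omega_k}{d_{ik}}.
\]
Then $Q=V^2\omega_1\omega_2\omega_3$, and $\omega_i\le1$ on $\cR$. This proves the first assertion.

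At each point of $\cR$ some $\omega_k$ is $\gg1$. Indeed, $\omega_3\gg1$ if $\beta_2\ge(\alpha_2+\alpha_3)/2$, and otherwise $\omega_1+\omega_2\gg1$. With $y=1+\alpha_2-\beta_2$ we also have on $\cR$
\[
\frac{d+y}{dT}\ll\omega_1\ll\frac{d+y}T,\qquad\frac y{dT}\ll\omega_2\ll\frac yT,\qquad\omega_3\ge\frac1T.
\]
These imply
\begin{equation}\label{eq:star}
\omega_1^*\ll\omega_1,\qquad\omega_2^*\ll\omega_2+1/T,\qquad\omega_3^*\ll\omega_3.
\end{equation}

We claim that a subset of $\cR$ on which $\omega_k\gg1$ is covered by a single datum of cost
\begin{equation}\label{eq:costI}
\mathcal C\ll V(y_iy_j)^{13/20},
\end{equation}
where $y_i$ and $y_j$ are the suprema of $\omega_i^*$ and $\omega_j^*$ on the subset. Label the indices so that $y_i\le y_j$. Since $d_{ik}\le d_{ij}d_{jk}$, we have $\omega_j^*/d_{ij}\le\omega_i^*$. Hence
\[
y_j\ll1,\qquad d_{ik}y_i\gg1,\qquad d_{jk}y_j\gg1,\qquad y_j/d_{ij}\le y_i.
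\]
Take
\[
s_1=\frac{d_{ij}d_{jk}}T,\quad s_2=\frac T{d_{jk}},\quad U_1\asymp d_{ik}y_i,\quad U_2\asymp d_{jk}y_j,\quad C_1\asymp d_{ik},\quad C_2\asymp d_{jk}.
\]
Then $s_1,s_2\ge1$, and condition (I) holds because $T/s_1=d_{ik}T^2/V\ll d_{ik}$. To check \eqref{eq:family}, note first that $q_i/S=d_{ik}\omega_i$ and $q_j/S=d_{jk}\omega_j$. Next,
\[
p\ll1+\frac{q_i+q_j}{d_{ij}}\ll d_{ik}y_i+d_{jk}y_j.
\]
The first inequality is trivial if $d_{ij}\le2$. Otherwise it holds because the values of $(z-\beta_1)(z-\beta_2)$ at $\alpha_i$ and $\alpha_j$ differ by $(\alpha_i-\alpha_j)(\alpha_i+\alpha_j-\beta_1-\beta_2)$. Since $d_{ik}\le T\le d_{ij}+d_{ik}$, we obtain
\[
\frac p{s_1}\ll d_{ik}y_i+\Big(1+\frac{d_{ik}}{d_{ij}}\Big)y_j\ll d_{ik}y_i,\qquad\frac p{s_2}\ll d_{jk}(y_i+y_j)\ll d_{jk}y_j.
\]
This proves the claim.

Now put $\varrho=M/V$, and consider first the points with $q_2\ge d/2$. There $\omega_2\gg1/T$, so \eqref{eq:star} gives $\omega_i^*\ll\omega_i$ for all three indices. Divide these points according to an index $k$ with $\omega_k\gg1$. Then $\omega_i\omega_j\asymp\varrho^2$ and $\varrho^2\ll\omega_i\le1$. Split the range of $\omega_i$ into $20$ intervals, on each of which it varies by a factor $O(\varrho^{-1/10})$. Each resulting set has $y_iy_j\ll\varrho^{19/10}$. By \eqref{eq:costI} its cost is $\ll V\varrho^{247/200}\le M\varrho^{1/5}$.

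At the remaining points $q_2<d/2$, so both $\beta_1$ and $\beta_2$ lie within $d/2$ of $\alpha_2$. Hence $q_1\asymp d^2$, $q_3\asymp T^2$ and $q_2\asymp X:=(M/dT)^2$. There are two ways to cover all these points at once. We have $\omega_3\gg1$, $\omega_1^*\ll d/T$ and $\omega_2^*\ll1/T$, so \eqref{eq:costI} gives a datum with
\[
\mathcal C/M\ll G_1:=d^{13/20}T^{-3/10}X^{-1/2}.
\]
Alternatively, take a datum of type (II). For it $p\ll q_2$, so we may choose $U_\nu\asymp X$ and $C_\nu\asymp dT$. This gives
\[
\mathcal C/M\ll G_2:=(dT)^{-3/10}X^{4/5}.
\]
Since $G_1^8G_2^5=d^{37/10}T^{-39/10}\le T^{-1/5}$, one of $G_1$ and $G_2$ is at most $T^{-1/65}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
In Lemma \ref{lem:AFE}, consider the $\sigma$ with $\Xi\le1+\dist(\sigma)<2\Xi$ for which the nearest point of $\cR$ has $M\le\sqrt Q<2M$. Here $\Xi\ge1$ and $1\le M\le V$ are powers of $2$. In passing between $\sigma$ and the nearest point, each of $p,q_1,q_2,q_3$ changes by a factor $O(\Xi^2)$. So these $\sigma$ lie in the families of the data from Lemma \ref{lem:cover}, once $U_\nu$ and $C_\nu$ are multiplied by $O(\Xi^2)$. All resulting losses are bounded powers of $\Xi$, and the sum over $\Xi$ converges when $K$ is large. Theorem \ref{thm:mean} now gives
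\begin{align*}
N(F)&\ll\sum_M\Big(\sum_m\frac{a(m)M}{(m+M)^2}+\cL\big((M/V)^{1/5}+T^{-1/65}\big)\Big)\\
&\ll\sum_m\frac{a(m)}m\min\Big(1,\frac Vm\Big)+\cL.
\end{align*}
The last sum is $O(\cL)$ by Lemma \ref{lem:RS}(a).
\end{proof}

\section{The lower bound}\label{sec:lower}

Let $\varepsilon>0$ be a small absolute constant, and let $\eta>0$ be sufficiently small in terms of $\varepsilon$. The constants in exponents $O(\varepsilon)$ and $O(\eta)$ are absolute. We call a contribution \emph{negligible} if it is $O_K(\cL T^{-K})$ for every $K$. For trivial estimates we use $|A(l,n)|^2\ll\cL l^2n$, which follows from Lemma \ref{lem:RS}(b), together with $\lambda_\phi(n)\ll n$ and the polynomial growth of $d\phi$.

Let $D_N^0$ be the sum \eqref{eq:DN} with $w(x)$ replaced by $w_0(x)=\exp(-\log^2x)$. By Plancherel's formula,
\[
\int_0^\infty|D_N^0(\sigma)|^2\frac{dN}N=\frac12\int_\mr|L(\tfrac12,\sigma_y)|^2e^{-y^2/2}dy.
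\]
If $\dist(\sigma)\le1$, then $\mathfrak h(\sigma_y)\gg V^{-1}e^{-O(|y|)}$ by \eqref{eq:weight}. Hence \eqref{eq:spectral} gives
\begin{equation}\label{eq:lower1}
N(F)\gg\frac1V\int_1^{N_0}\int_{\dist(\sigma)\le1}|D_N^0(\sigma)|^2d\sigma\frac{dN}N,\qquad N_0=V^{1/2}T^\eta.
\end{equation}
Let $w_1$ be a smooth truncation of $w_0$ that is supported on $[T^{-\eta},T^\eta]$, equals $w_0$ on $[T^{-\eta/2},T^{\eta/2}]$, and satisfies $x^jw_1^{(j)}(x)\ll_j1$. Replacing $D_N^0$ by the corresponding sum $D_N^1$ has a negligible effect.

Fix a nonzero smooth function $g\ge0$ supported in $[0,\frac14]$. Put $G=T^{1-\eta}$, and for $d_{23}/5\le\tau_0\le d_{23}/4$ let $k(\tau)=\exp(-(\tau-\tau_0)^2/G^2)$.

\begin{mylemma}\label{lem:asymp}
For $1\le N\le N_0$ we have
\[
\int|D_N^1(\sigma)|^2g\Big(\frac{\beta_1-\alpha_2}d\Big)k(\tau)d\sigma=\mathfrak c\,d\,\tau_0G\sum_m\frac{a(m)}mw_1\Big(\frac mN\Big)^2+O(\cL\,dT^{2-2\eta}),
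\]
where $\mathfrak c>0$ and $\mathfrak c\asymp1$.
\end{mylemma}

\begin{proof}
Substitute $t=\beta_1-\tau$ and open the square, writing $m=l^2n$ and $m'=l'^2n'$. With a negligible error, the weight $k(\tau)(m/m')^{i\tau}$ on $\tau>0$ may be replaced by the even function
\[
f(\tau)=k(\tau)(m/m')^{i\tau}+k(-\tau)(m/m')^{-i\tau}.
\]
We apply Theorem \ref{thm:Kuz} to it. The function
\[
\mathcal K(y)=\int_\mr e^{-r^2+iry}\Big(1+\frac{Gr}{\tau_0}\Big)\tanh(\pi(\tau_0+Gr))dr
\]
is of Schwartz class uniformly in all parameters, and $\mathcal K(0)=\sqrt\pi+o(1)$. We have
\[
f^\flat(0)=\tau_0G(m/m')^{i\tau_0}\mathcal K(G\log(m/m')).
\]
If $n=n'$ and $l\ne l'$, then $G|\log(m/m')|\gg T^{1/4-2\eta}$, because $l,l'\ll T^{3/4+\eta}$. So the diagonal gives the stated main term, up to a negligible error.

We turn to the Kloosterman sums. Shifting the contour in the Bessel transforms gives $I_\pm(x)\ll T^{O(1)}x^{3/4}$ for $x\le1$. With Weil's bound, this allows us to discard all $c$ beyond a large power of $T$. In the formula for $I_\pm$ write the $\tau$-integral over $\mr$, replace $\cos(2\tau v)$ by $e^{2i\tau v}$ using the symmetry in $v$, and substitute $2v+\log(m/m')=y/G$. The result is
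\begin{equation}\label{eq:Ipm}
I_\pm\Big(\frac{4\pi\sqrt{nn'}}c\Big)=\frac{\tau_0}2\int_\mr\mathcal K(y)e^{i\tau_0y/G}\cos\Big(\frac{2\pi(m'e^{y/2G}\pm me^{-y/2G})}{cll'}\Big)dy.
\end{equation}
This is $O(T)$, and we may truncate it smoothly to $|y|\le T^\eta$. If $cll'>NT^\eta/G$, the cosine has bounded derivatives there. Since $\tau_0/G\asymp T^\eta$, integration by parts shows that such terms are negligible. We may therefore assume
\begin{equation}\label{eq:crange}
cll'\le C:=NT^\eta/G\ll d^{1/2}T^{3\eta}.
\end{equation}

Suppose first that $d\ge T^\varepsilon$. The $\beta_1$-integral is $O(d)$, and the terms with $|m-m'|>NT^{2\eta}/d$ are negligible. Apply Weil's bound and the inequality $2|xy|\le|x|^2+|y|^2$. The Kloosterman sums contribute
\begin{align*}
&\ll dT^{1+\eta}\sum_{l^2n\le NT^\eta}\frac{|A(l,n)|^2}{l^2n}\sum_{l'\le C}\Big(1+\frac{NT^{2\eta}}{dl'^2}\Big)\sum_{c\le C}\frac{(n,c)^{1/2}}{c^{1/2}}\\
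&\ll\cL T^{1+O(\eta)}NC^{1/2}\ll\cL\,d^{3/4}T^{2+O(\eta)}.
\end{align*}
Here we used $C\le NT^{2\eta}/d$ and Lemma \ref{lem:RS}(a). This is acceptable when $\eta$ is small in terms of $\varepsilon$.

Now suppose that $d<T^\varepsilon$. By \eqref{eq:crange}, we have $c,l,l'\ll T^{O(\varepsilon)}$ and $N=T^{1+O(\varepsilon)}$. Fix $c,l,l',\beta_1$ and $y$, and open the Kloosterman sum and the cosine in \eqref{eq:Ipm}. The sums over $n$ and $n'$ separate. Up to complex conjugation, each has the form
\begin{equation}\label{eq:twist}
\sum_nA(l,n)e\Big(\frac{\bar bn}q\Big)\psi(n),\qquad\psi(x)=(l^2x)^{-1/2-i\beta_1}w_1\Big(\frac{l^2x}N\Big)e(\varkappa x),
\end{equation}
with $q\ll T^{O(\varepsilon)}$ and $\varkappa\ll T^{-1+O(\varepsilon)}$. On $\re s=\varepsilon$, integration by parts gives
\[
\widetilde\psi(-s)\ll T^{-1/2+O(\varepsilon)}(1+|\im s+\beta_1|)^{-10}.
\]
The ratio of gamma functions in Theorem \ref{thm:Vor} is $\ll\prod_i(1+|\im s+\alpha_i|)^{1/2+\varepsilon-\re\mu_i}$. Both $\alpha_1$ and $\alpha_2$ lie within $T^\varepsilon$ of $\beta_1$, while $\alpha_3-\beta_1\ll T$ and $\re\mu_3=0$. Hence $\Psi_\pm(x)\ll T^{O(\varepsilon)}x^{-\varepsilon}$. Estimating the dual sum trivially and using Cauchy's inequality, we find that \eqref{eq:twist} is
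\[
\ll T^{O(\varepsilon)}\sum_{n_1|ql}\sum_{n_2}\frac{|A(n_1,n_2)|}{n_2^{1+\varepsilon}}\ll T^{O(\varepsilon)}Z(1+\varepsilon)^{1/2}\ll T^{O(\varepsilon)}\cL^{1/2}.
\]
The Kloosterman sums therefore contribute $O(\cL T^{1+O(\varepsilon)})$, which is acceptable when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
In Lemma \ref{lem:asymp}, the range $|\tau-\tau_0|>d_{23}/100$ is negligible. On the rest of the support we have $\alpha_2\le\beta_1\le\alpha_1+\frac14$ and $\alpha_3\le\beta_2\le\alpha_2$, so $\dist(\sigma)\le1$. Moreover $G^{-1}\int k(\tau)d\tau_0\le\sqrt\pi$ for every $\tau$. Integrate the formula of the lemma against $G^{-1}d\tau_0\,dN/N$, and insert the result in \eqref{eq:lower1}. Since $V\asymp dT^2$, we obtain
\[
N(F)+\cL T^{-\eta}\log T\gg\sum_{m\le N_0}\frac{a(m)}m.
\]
By Lemma \ref{lem:RS}(c) the right side is $\gg\cL$. As $T$ is large, it follows that $N(F)\gg\cL$.
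\end{proof}

\end{document}
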